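\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{mathrsfs}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\caC}{\mathcal{C}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\KGL}{\mathsf{KGL}}
\newcommand{\KQ}{\mathsf{KQ}}
\newcommand{\KT}{\mathsf{KT}}
\newcommand{\MGL}{\mathsf{MGL}}
\newcommand{\MU}{\mathsf{MU}}
\newcommand{\MZ}{\mathsf{M}\mathbb{Z}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\MFG}{\mathcal{M}_{\mathrm{fg}}}
\newcommand{\Mod}{\mathrm{Mod}}
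\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\IndCoh}{\mathrm{IndCoh}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\cell}{\mathrm{cell}}

\title{{\bf Motivic slices and formal groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Guti\'errez, R\"ondigs, Spitzweck and {\O}stv{\ae}r proved that the slices of the motivic sphere form a graded $E_\infty$-algebra, and asked whether this algebra has a purely topological description.
We show that it is motivic cohomology tensored with the cochain algebra of the moduli stack of formal groups.
This holds integrally and over every quasi-compact quasi-separated scheme.
It follows that the slices of any motivic spectrum form a sheaf of motives on that stack.
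We determine the $E_\infty$-structures on the slices of algebraic cobordism, algebraic and hermitian $K$-theory and Witt theory, which settles the other multiplicative questions of those authors.
Over a finite field of characteristic $p$, we show that the slice functor identifies $p$-local cellular spectra with ind-coherent sheaves on the stack, and we describe the whole slice tower.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

This paper determines the multiplicative structure on the layers of Voevodsky's slice tower \cite{Voe}
\[
\cdots\longrightarrow f_{q+1}\unit\longrightarrow f_q\unit\longrightarrow\cdots\longrightarrow f_0\unit=\unit
\]
of the motivic sphere spectrum over a base scheme $S$.
By the work of Guti\'errez, R\"ondigs, Spitzweck and {\O}stv{\ae}r \cite{GRSO}, the layers $s_q\unit$ assemble into a graded $E_\infty$-algebra $s_*\unit$, and the slices of every motivic spectrum form a module over it.
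Thus $s_*\unit$ acts on the input of every slice spectral sequence.
In \cite[\S6]{GRSO} it is posed as an open problem to describe this $E_\infty$-algebra in topological terms.
Similar questions are raised there for $\MGL$, $\KGL$, hermitian $K$-theory $\KQ$ and Witt theory $\KT$.

The answer involves the graded $E_\infty$-algebra over $\Z$
\[
A=\Tot\big(\pi_{2*}\MU^{\wedge(\bullet+1)}\big),\qquad A_q=R\Gamma(\MFG,\omega^{\otimes q}),
\]
whose homology is the Adams--Novikov $E_2$-term.
Here $\MFG$ is the moduli stack of formal groups.
We construct an equivalence of graded $E_\infty$-algebras
\[
s_*\unit\simeq\big(\Sigma^{2q,q}\MZ\otimes A_q\big)_{q\in\Z}
\]
and a symmetric monoidal equivalence
\[
\Mod_{s_*\unit}\big(\SH(S)^\Z\big)\simeq\Mod_{\MZ}\big(\SH(S)\big)\otimes_{\D(\Z)}\IndCoh(\MFG).
\]
So the target of the slice functor is a tensor product of two factors.
One is the category of motives, and the other is topological and independent of $S$.

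The additive form of $s_*\unit$ was conjectured by Voevodsky \cite{Voe}, who also proposed to compute it by resolving the sphere by powers of $\MGL$.
This was carried out by Levine \cite{Lev} and by R\"ondigs, Spitzweck and {\O}stv{\ae}r \cite{RSO1}, with residue characteristics inverted.
The latter paper also studies products in the homotopy category.
We use the same resolution.
What we add is that each of its terms has slices lying in an ordinary category, so that no higher coherences need to be computed.
We can work integrally and over any base because of two recent theorems: base change for the zero slice, due to Bachmann, Elmanto and Morrow \cite{BEM}, and the Hopkins--Morel equivalence at the characteristic, due to Bachmann and Hopkins \cite{BHop}.

The paper is organized as follows.
Section \ref{sec:axioms} treats slice filtrations whose zero slice has endomorphism ring $\Z$.
Section \ref{sec:example} states the results we quote from motivic homotopy theory and verifies the axioms.
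The main theorems are formulated and proved in Section \ref{sec:main}, and Section \ref{sec:spectra} contains examples.
Appendix \ref{app} collects what we need about formal groups.

Here are some of the consequences.
The slices of an effective motivic spectrum, cellular or not, are built from the slices of its motive and the complexes $A_q$.
For a large class of cellular spectra, an action of a colored operad on the slices depends only on the underlying action in the homotopy category.
The graded $E_\infty$-algebras $s_*\MGL$ and $s_*\KGL$ are formal, and $s_*\KGL$ agrees with Spitzweck's periodization of motivic cohomology.
On the other hand, $s_*\unit$ is not formal at any prime.
Over fields of characteristic different from two there are $E_\infty$-equivalences
\[
s_0\KQ\simeq\MZ\otimes\Z^{hC_2},\qquad s_0\KT\simeq\MZ\otimes\Z^{tC_2}.
\]
They refine the homotopy ring structures found in \cite{RO2} and the comparison with homotopy fixed points in \cite{RSO3}.

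In characteristic $p$ we go beyond the layers.
Over an algebraic extension of $\Fp$, the slice functor gives an equivalence between $p$-local cellular spectra and $p$-local $A$-modules.
It takes the slice tower of the sphere to the tower of ideals $A_{\geq q}$.
The $p$-completed stable stems in this situation were computed in \cite{BHop}, and we use part of that computation.
The equivalence is an analogue of the description of modules over the cofiber of $\tau$ in \cite{GWX}; see also \cite{BKWX}.
Over every other field the slice functor loses information (Remark \ref{rem:sharp}), and we do not determine the slice differentials away from the characteristic.

We use $\infty$-categories as in \cite{HA}, and write $\map$ for mapping spectra.
``Commutative algebra'' and ``$E_\infty$-algebra'' are synonyms.
Graded objects carry the Day convolution, and the grading is called the weight.
Thus the discrete commutative algebras in the graded derived category $\D(\Z)^\Z$ are the graded rings which are commutative without signs.

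\section{Axiomatic setting}\label{sec:axioms}

\subsection{The graded slice functor}

Let $\caC$ be a presentably symmetric monoidal stable $\infty$-category with compact unit $\unit$.
Fix an invertible object $T$ and a full subcategory $\caC_0$, and put $\caC_q=T^q\otimes\caC_0$.
We assume:
\begin{enumerate}
\item[(S1)] $\caC_0$ is the localizing subcategory generated by a set of compact objects of $\caC$.
\item[(S2)] $\caC_0$ contains $\unit$ and $T$, and is closed under tensor products.
\end{enumerate}
Let $f_q$ be the colocalization onto $\caC_q$, and let $s_q$ be the cofiber of $f_{q+1}\to f_q$.
By (S1) these functors preserve colimits.
An object is a \emph{$q$-slice} if it lies in $\caC_q$ and is right orthogonal to $\caC_{q+1}$.
The $q$-slices form a localizing subcategory.
An object is \emph{cellular} if it lies in the localizing subcategory $\caC^\cell$ generated by the $T^q$, $q\in\Z$.

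The towers $X_\bullet$ with $X_q\in\caC_q$ for all $q$ form a symmetric monoidal subcategory of the filtered objects of $\caC$.
The colimit functor on this subcategory is symmetric monoidal, and its right adjoint is $\E\mapsto f_\bullet\E$.
Passing to the associated graded, we get a lax symmetric monoidal functor
\[
s_*\colon\caC\longrightarrow\caC^\Z .
\]
The resulting structure on the slices of a commutative algebra $\E$ is that of \cite{GRSO}.
Indeed, the latter is characterized by the multiplicativity of the maps $\E\leftarrow f_*\E\to s_*\E$ \cite[Propositions 5.3, 5.4]{GRSO}.

Put $\sfH=s_0\unit$, regarded as a commutative algebra in weight zero.
There is a map of algebras $\sfH\to s_*\unit$.
Hence $s_*$ takes values in $s_*\unit$-modules, and in particular in $\Mod_\sfH(\caC^\Z)$.
The following is \cite[Theorem 5.2(ii)]{GRSO} in our setting.

\begin{lemma}\label{lem:kunneth}
If $\E$ is cellular, then $s_*\E\otimes_{s_*\unit}s_*\E'\to s_*(\E\otimes\E')$ is an equivalence for every $\E'$.
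\end{lemma}
\begin{proof}
Both sides preserve colimits in $\E$.
For $\E=T^q$, the map in weight $j$ is the equivalence $T^q\otimes s_{j-q}\E'\simeq s_j(T^q\otimes\E')$.
\end{proof}

\subsection{Constant objects}

For the rest of this section we also assume:
\begin{enumerate}
\item[(S3)] $\map(\unit,\sfH)$ is the discrete ring $\Z$.
\item[(S4)] The transposition of $T\otimes T$ induces the identity of the $\sfH$-module $T\otimes T\otimes\sfH$.
\end{enumerate}
Write $\sfH\{q\}$ for the $\sfH$-module $T^q\otimes\sfH$ placed in weight $q$.
A graded $\sfH$-module is \emph{constant} if it lies in the localizing subcategory generated by the $\sfH\{q\}$.
Write $\Z\{q\}$ for the group $\Z$ placed in weight $q$.

\begin{proposition}\label{prop:phi}
There is a colimit preserving symmetric monoidal functor
\[
\Phi\colon\D(\Z)^\Z\longrightarrow\Mod_\sfH(\caC^\Z)\qquad\text{with}\qquad\Phi(\Z\{q\})=\sfH\{q\}.
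\]
Any such functor is fully faithful, and its image consists of the constant modules.
\end{proposition}
\begin{proof}
By (S3), the spectrum of maps from $\sfH\{q\}$ to $\sfH\{q'\}$ is $\Z$ if $q=q'$.
It is zero otherwise, since the weights differ.
Hence the finite sums of the $\sfH\{q\}$ span an ordinary additive category $\mathcal P$, which is closed under tensor products.

By (S4), the invertible object $\sfH\{1\}$ of $\mathcal P$ has trivial self-braiding.
In an ordinary symmetric monoidal category, this is exactly the condition for its powers to define a symmetric monoidal functor from the discrete group $\Z$.
Extend this functor additively to the category $\mathcal L$ of finitely generated free graded abelian groups.
The $\infty$-category $\D(\Z)^\Z$ is obtained from $\mathcal L$ by freely adjoining sifted colimits and then stabilizing.
Both operations are compatible with symmetric monoidal structures \cite[\S\S4.8.1, 4.8.2]{HA}.
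So $\mathcal L\to\mathcal P$ extends to the required functor.

Any such $\Phi$ sends the compact generators $\Z\{q\}$ to compact objects, and it is an equivalence on the mapping spectra between them.
This implies the last assertion.
\end{proof}

Fix such a functor $\Phi$.
We also write $T^q\otimes\sfH\otimes V_q$ for $\Phi(V)_q$.
The right adjoint $\Gamma$ of $\Phi$ is lax symmetric monoidal and preserves colimits.
On underlying spectra, $\Gamma(N)_q=\map(T^q,N_q)$.
The next result shows that the $\sfH$-linear structure is not an additional choice.

\begin{proposition}\label{prop:algebras}
The functor $\Phi$ induces a fully faithful functor $\CAlg(\D(\Z)^\Z)\to\CAlg(\caC^\Z)$.
An algebra $P$ lies in its image if and only if every $P_q$ lies in the localizing subcategory of $\caC$ generated by $T^q\otimes\sfH$.
\end{proposition}
\begin{proof}
The localization $s_0$ of $\caC_0$ is compatible with tensor products, because $\caC_1$ is a tensor ideal in $\caC_0$.
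Thus $\sfH$ is initial among the commutative algebras which are $0$-slices.
If $P_0$ is a $0$-slice, the space of algebra maps $\sfH\to P$ is therefore contractible.
Together with Proposition \ref{prop:phi}, this proves full faithfulness.

The stated condition is clearly necessary.
If $P$ satisfies it, then $P$ is an $\sfH$-algebra by the above.
Let $Y$ be the weight $q$ part of the cofiber of the counit $\Phi\Gamma P\to P$.
Then $\map(T^q,Y)=0$, and $Y$ lies in the localizing subcategory generated by $T^q\otimes\sfH$.
In particular $Y$ is a $q$-slice, so that $\map(T^q\otimes\sfH,Y)\simeq\map(T^q,Y)=0$.
Hence $Y=0$.
\end{proof}

Define the lax symmetric monoidal functor
\[
\F=\Gamma\circ s_*\colon\caC\longrightarrow\D(\Z)^\Z .
\]
It preserves colimits.
There are natural \emph{edge maps}
\begin{equation}\label{eq:edge}
\map(T^q,\E)\simeq\map(T^q,f_q\E)\longrightarrow\F(\E)_q .
\end{equation}
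If $\E$ is a ring, they define a ring homomorphism $\bigoplus_q[T^q,\E]\to\pi_0\F(\E)$.

\subsection{Resolutions}

Let $\M$ be a commutative algebra in $\caC$ with the following properties:
\begin{enumerate}
\item[(M1)] The fiber $I$ of $\unit\to\M$ lies in $\caC_1$.
\item[(M2)] For every $n\geq0$, the module $s_*(\M^{\otimes(n+1)})$ is constant and $\F(\M^{\otimes(n+1)})$ is discrete.
\end{enumerate}
Let $R^\bullet=\pi_0\F(\M^{\otimes(\bullet+1)})$.
This is a cosimplicial graded commutative ring.

\begin{lemma}\label{lem:descent}
For $\E\in\caC_n$ and $m\geq\max(q-n,0)$, the map $s_q\E\to\Tot_m\,s_q(\M^{\otimes(\bullet+1)}\otimes\E)$ is an equivalence.
Consequently $\F(\E)\simeq\Tot\,\F(\M^{\otimes(\bullet+1)}\otimes\E)$.
\end{lemma}
\begin{proof}
The partial totalization $\Tot_m$ is the limit of a punctured cube, so it commutes with exact functors.
The fiber of $\E\to\Tot_m(\M^{\otimes(\bullet+1)}\otimes\E)$ is $I^{\otimes(m+1)}\otimes\E$.
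It lies in $\caC_{n+m+1}$, on which $s_q$ vanishes.
The second claim follows since $\Gamma$ preserves limits.
\end{proof}

\begin{proposition}\label{prop:sphere}
There are equivalences of commutative algebras
\[
\F(\unit)\simeq\Tot\,R^\bullet\qquad\text{and}\qquad s_*\unit\simeq\Phi(\Tot\,R^\bullet).
\]
On $\caC^\cell$, the counit $\Phi\F\to s_*$ is an equivalence of lax symmetric monoidal functors, and $\F\colon\caC^\cell\to\Mod_{\F(\unit)}(\D(\Z)^\Z)$ is symmetric monoidal.
\end{proposition}
\begin{proof}
Discrete commutative algebras span a full subcategory of $\CAlg(\D(\Z)^\Z)$, and it is the ordinary category of graded commutative rings.
By (M2), the cosimplicial commutative algebra $\F(\M^{\otimes(\bullet+1)})$ takes values in this subcategory.
It is therefore equivalent to $R^\bullet$ as a coherent diagram.
Lemma \ref{lem:descent} now gives the first equivalence.

The same lemma exhibits $s_q\unit$, placed in weight $q$, as a finite limit of constant modules.
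Summing over $q$ shows that $s_*\unit$ is constant.
Hence $s_*T^q$ is constant, and so is $s_*\E$ for every cellular $\E$.
For such $\E$ the counit $\Phi\Gamma s_*\E\to s_*\E$ is an equivalence.
The counit is a lax symmetric monoidal transformation, so the case $\E=\unit$ gives the second equivalence.

Finally, $\Gamma$ restricts to a symmetric monoidal equivalence from constant modules to $\D(\Z)^\Z$.
The last claim thus follows from Lemma \ref{lem:kunneth}.
\end{proof}

\section{The motivic slice filtration}\label{sec:example}

All schemes are quasi-compact and quasi-separated.
Take $\caC=\SH(S)$ and $T=\Sigma^{2,1}\unit$, and let $\caC_0$ be the subcategory of effective spectra.
Then (S1) and (S2) hold.
We write $\MZ=s_0\unit$.
Call $S$ \emph{basic} if it is the spectrum of a field or of a Dedekind domain.
Let $L$ be the Lazard ring, and let $L^\bullet$ be the cosimplicial ring of Appendix \ref{app}.
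We use the following known results.

\begin{enumerate}
\item[(F1)] For every morphism $g\colon S'\to S$, the map $g^*\MZ_S\to\MZ_{S'}$ is an equivalence \cite{BEM}.
Over a basic scheme, $\MZ$ represents Bloch--Levine motivic cohomology \cite[Theorem B.4]{BHoy}, \cite{Spi3}.
In particular $\map(\unit,\MZ)\simeq\Z$ there.
\item[(F2)] $\MGL$ is a cellular $E_\infty$-ring spectrum, and the cofiber of its unit is $1$-effective \cite{Spi1}.
The $n+1$ orientations of $\MGL^{\wedge(n+1)}$ define a map of cosimplicial graded rings $L^\bullet\to\pi_{2*,*}\MGL^{\wedge(\bullet+1)}$.
The monomials in the $b^{(j)}_i$ form a basis of $\MGL^{\wedge(n+1)}$ as a module over the first factor \cite[\S6]{NSO}.
\item[(F3)] If $x_1,x_2,\dots$ are homogeneous polynomial generators of $L$, then $\MGL/(x_1,x_2,\dots)\simeq\MZ$.
In particular $\MZ$ is cellular.
The map of $\MZ$-modules $\Sigma^{2q,q}\MZ\otimes L_q\to s_q\MGL$ induced by $L\to\pi_{2*,*}\MGL$ is an equivalence.
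The spectrum $f_q\MGL$ is a colimit of spectra $\Sigma^{2j,j}\MGL$ with $j\geq q$.
\end{enumerate}
The first assertion of (F3) is due to Hopkins, Morel and Hoyois \cite{Hoy} away from the characteristic, and to Bachmann and Hopkins \cite[\S7]{BHop} in general.
The assertions about $s_q$ and $f_q$ follow from it by \cite[Theorem 4.7 and its proof]{Spi1}.

\begin{lemma}\label{lem:verify}
If $S$ is basic, then {\rm(S3)} and {\rm(S4)} hold, $\MGL$ satisfies {\rm(M1)} and {\rm(M2)}, and $R^\bullet\cong L^\bullet$.
\end{lemma}
\begin{proof}
Axioms (S3) and (M1) are contained in (F1) and (F2).
The ring map $\MGL\to s_0\MGL\simeq\MZ$ orients $\MZ$.
The Thom class of the trivial bundle of rank two is invariant under interchanging the coordinates, which gives (S4).

Composing the map of (F2) with the edge maps gives a map of cosimplicial rings $L^\bullet\to R^\bullet$.
Since $L^n$ is a free abelian group, this determines a map of graded $\MZ$-modules $\Phi(L^n)\to s_*(\MGL^{\wedge(n+1)})$.
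It is an equivalence for $n=0$ by (F3).
For general $n$, (F2) identifies it with a sum of shifts of the map for $n=0$, indexed by the monomials in the $b_i^{(j)}$.
This proves (M2), and also that $L^\bullet\to R^\bullet$ is an isomorphism.
\end{proof}

A pullback functor $g^*$ is symmetric monoidal and preserves $q$-effective spectra.
By adjunction there is a lax symmetric monoidal transformation $g^*f_\bullet\to f_\bullet g^*$, and hence one $g^*s_*\to s_*g^*$.

\begin{lemma}\label{lem:basechange}
For every $g\colon S'\to S$, these two transformations are equivalences on cellular spectra.
\end{lemma}
\begin{proof}
All functors involved preserve colimits and are compatible with $T$-suspension, so it suffices to treat the sphere.
By the two out of three property we may assume $S=\Spec(\Z)$.
By Proposition \ref{prop:sphere}, $s_j\unit$ lies in the localizing subcategory generated by $\Sigma^{2j,j}\MZ$.
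By (F1), $g^*s_j\unit$ is then a $j$-slice.
The cofiber of $g^*f_q\unit\to\unit$ is a finite extension of the $g^*s_j\unit$ with $0\leq j<q$.
It is therefore right orthogonal to the $q$-effective spectra.
Since $g^*f_q\unit$ is $q$-effective, it is the $q$-effective cover of the sphere.
\end{proof}

\section{Slices of rings and modules}\label{sec:main}

Let $\Phi_S$ be the composite of the functor $\Phi$ for $\Spec(\Z)$ with pullback to $S$.
It is symmetric monoidal, preserves colimits, and satisfies
\[
\Phi_S(V)_q=\Sigma^{2q,q}\MZ\otimes V_q .
\]
If $S$ is basic, then $\Phi_S$ is a functor as in Proposition \ref{prop:phi}, and we use it to define $\F$.
Recall from Appendix \ref{app} that $A=\Tot\,L^\bullet$ and $\IndCoh(\MFG)=\Mod_A(\D(\Z)^\Z)$.

\begin{theorem}\label{thm:sphere}
For every scheme $S$ there is an equivalence of graded $E_\infty$-algebras
\[
s_*\unit\simeq\Phi_S(A),
\]
compatible with base change.
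It induces a symmetric monoidal equivalence
\[
\Mod_{\MZ}(\SH(S))\otimes_{\D(\Z)}\IndCoh(\MFG)\simeq\Mod_{s_*\unit}(\SH(S)^\Z).
\]
\end{theorem}

Over a basic scheme, call a spectrum $\E$ \emph{even} if it is cellular, it is $n$-effective for some $n\in\Z$, and $\F(\MGL\wedge\E)$ is discrete.

\begin{theorem}\label{thm:cellular}
Let $S$ be basic.
\begin{itemize}
\item[\rm(i)] The functor $\F\colon\SH(S)^\cell\to\IndCoh(\MFG)$ is symmetric monoidal, preserves colimits and commutes with base change between basic schemes.
On cellular spectra, $s_*\simeq\Phi_S\F$ as lax symmetric monoidal functors.
\item[\rm(ii)] If $\E$ is even, then $N(\E)=\pi_0\F(\MGL\wedge\E)$ is a comodule over $(\MU_{2*},\MU_{2*}\MU)$, and $\F(\E)$ is its cobar complex $R\Gamma(N(\E))$.
\item[\rm(iii)] Let $\caO$ be a colored operad in spaces, and let $(\E_c)_c$ be an $\caO$-algebra in $\SH(S)$ with every $\E_c$ even.
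Then there is an equivalence of $\caO$-algebras
\[
(s_*\E_c)_c\simeq\big(\Phi_S\,R\Gamma(N(\E_c))\big)_c ,
\]
where $\caO$ acts on the comodules $N(\E_c)$ through the discrete operad $\pi_0\caO$.
\item[\rm(iv)] Suppose $S$ has a complex point, $\E$ is even, and $\MGL\wedge\E$ is a sum of modules $\Sigma^{2q,q}\MGL$.
Then $N(\E)\cong\MU_{2*}(\E(\mathbb C))$, naturally in $\E$ and compatibly with products.
\end{itemize}
\end{theorem}

The next theorem requires no cellularity.

\begin{theorem}\label{thm:general}
Let $S$ be any scheme and let $\E\in\SH(S)$ be $n$-effective.
Then the $\MZ$-module $s_q\E$ has a natural finite filtration with quotients
\[
\Sigma^{2(q-j),q-j}s_j(\MZ\wedge\E)\otimes A_{q-j},\qquad n\leq j\leq q .
\]
If $\E=\Sigma^\infty X_+$ with $X$ smooth and projective of relative dimension $d$, only the terms with $0\leq j\leq d$ can be nonzero.
\end{theorem}

At the characteristic, the slices determine the spectrum.

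\begin{theorem}\label{thm:charp}
Let $k$ be an algebraic extension of $\Fp$.
Then
\[
\F\colon\SH(k)^\cell_{(p)}\longrightarrow\IndCoh(\MFG)_{(p)}
\]
is a symmetric monoidal equivalence.
It identifies the slice tower, as a lax symmetric monoidal functor, with the tower of weight truncations $V\mapsto V_{\geq\bullet}$.

For every $\Fp$-scheme $S$ there is a colimit preserving symmetric monoidal functor $\IndCoh(\MFG)\to\SH(S)_{(p)}$ which takes the filtered $E_\infty$-algebra $A_{\geq\bullet}$ to $f_\bullet\unit_{(p)}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Over $\Spec(\Z)$, the first equivalence follows from Proposition \ref{prop:sphere} and Lemma \ref{lem:verify}.
Pulling it back and applying Lemma \ref{lem:basechange} gives it over $S$.

The weight zero part of $\Phi_S$ makes $\Mod_{\MZ}(\SH(S))$ a commutative algebra over $\D(\Z)$.
Together with the inclusion of weight zero, $\Phi_S$ induces a symmetric monoidal functor
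\[
\Mod_{\MZ}(\SH(S))\otimes_{\D(\Z)}\D(\Z)^\Z\longrightarrow\Mod_{\MZ}(\SH(S)^\Z).
\]
Both sides are products of copies of $\Mod_{\MZ}(\SH(S))$ indexed by $\Z$, and on the $q$th factor the functor is $\Sigma^{2q,q}$.
So it is an equivalence.
Now tensor it over $\D(\Z)^\Z$ with $\Mod_A(\D(\Z)^\Z)$.
By \cite[\S4.8.5]{HA}, the right hand side becomes the category of modules over $\Phi_S(A)\simeq s_*\unit$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cellular}]
Part (i) follows from Proposition \ref{prop:sphere} and Lemmas \ref{lem:verify} and \ref{lem:basechange}.

For (ii) and (iii) we use the adjunction $(u,R\Gamma)$ of Appendix \ref{app}.
If $\E$ is cellular, then (i) gives
\[
u\F(\E)=L^\bullet\otimes_A\F(\E)\simeq\F(\MGL^{\wedge(\bullet+1)}\wedge\E).
\]
If moreover $\E$ is $n$-effective, Lemma \ref{lem:descent} shows that the unit
\begin{equation}\label{eq:unit}
\F(\E)\longrightarrow R\Gamma\,u\F(\E)
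\end{equation}
is an equivalence.
If $\E$ is even, the zeroth term of $u\F(\E)$ is discrete.
The other terms are flat base changes of it, so they are discrete as well.
Thus $u\F(\E)$ is a comodule, namely $N(\E)$.
This proves (ii).

The map \eqref{eq:unit} is a lax symmetric monoidal transformation.
Hence $(s_*\E_c)_c$ is obtained by applying $\Phi_SR\Gamma$ to the $\caO$-algebra $(u\F(\E_c))_c$ in $\QCoh(\MFG)$.
By Lemma \ref{lem:discrete}, the spaces of operations between comodules are discrete.
So this $\caO$-algebra is an ordinary $\pi_0\caO$-algebra in comodules, which proves (iii).

For (iv) we may assume $S=\Spec(\mathbb C)$ by (i).
Consider the maps given by the edge map and by complex realization,
\[
\pi_0\F(\MGL^{\wedge(n+1)}\wedge\E)\longleftarrow\pi_{2*,*}(\MGL^{\wedge(n+1)}\wedge\E)\longrightarrow\pi_{2*}(\MU^{\wedge(n+1)}\wedge\E(\mathbb C)).
\]
They are cosimplicial, natural and multiplicative.
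They are isomorphisms for $n=0$ and $\E=\unit$, because $\pi_{2*,*}\MGL\cong L$ over $\mathbb C$ \cite{Hoy}.
They are isomorphisms in general, because $\MGL^{\wedge(n+1)}\wedge\E$ is a sum of spectra $\Sigma^{2q,q}\MGL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Write $\overline N=s_*\MZ\otimes_{s_*\unit}N$ for an $s_*\unit$-module $N$.
Since $\MZ$ is cellular, Lemma \ref{lem:kunneth} gives $\overline{s_*\E}\simeq s_*(\MZ\wedge\E)$.
Note that $s_*\MZ$ is $\MZ$ placed in weight zero, and that $s_*\unit$ vanishes in negative weights.
So if $N$ vanishes in weights $<j$, then the bar construction shows that the same holds for $\overline N$, and that $\overline N_j\simeq N_j$.

We define modules $N^{(j)}$ for $j\geq n$, vanishing in weights $<j$.
Put $N^{(n)}=s_*\E$, and define $N^{(j+1)}$ by the cofiber sequence
\[
s_*\unit\otimes_{\MZ}N^{(j)}_j\longrightarrow N^{(j)}\longrightarrow N^{(j+1)},
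\]
where $N^{(j)}_j$ is placed in weight $j$.
The first map is an equivalence in weight $j$, so $N^{(j+1)}$ vanishes in weights $\leq j$.
The fiber of $\overline{N^{(j)}}\to\overline{N^{(j+1)}}$ is concentrated in weight $j$.
By induction,
\[
N^{(j)}_j\simeq\big(\overline{N^{(j)}}\big)_j\simeq\big(\overline{N^{(n)}}\big)_j\simeq s_j(\MZ\wedge\E).
\]
In weight $q$, the fibers of the maps $N^{(n)}\to N^{(j+1)}$ for $n\leq j\leq q$ filter $s_q\E$.
The quotients are $s_{q-j}\unit\otimes_{\MZ}s_j(\MZ\wedge\E)$, and they have the stated form by Theorem \ref{thm:sphere}.

For $X$ smooth and projective, Atiyah duality and the orientation of $\MZ$ give
\[
\MZ\wedge\Sigma^\infty X_+\simeq\Sigma^{2d,d}\,\underline{\mathrm{Hom}}(\Sigma^\infty X_+,\MZ).
\]
This spectrum is right orthogonal to the $(d+1)$-effective spectra, so its slices vanish in weights $>d$.
\end{proof}

The proof of Theorem \ref{thm:charp} needs two lemmas.
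In both, $k$ is algebraic over $\Fp$, and connectivity refers to the homotopy $t$-structure on $\SH(k)$.
Recall that $\pi_{a,b}\E$ is a group of sections over $k$ of the $(a-b)$th homotopy object of $\E$.
The spectrum $\MGL$ is connective, and $\unit/\eta\to\MGL$ is an equivalence on $0$-truncations \cite[Theorem 3.8]{Hoy}.

\begin{lemma}\label{lem:edgeMGL}
The edge maps \eqref{eq:edge} are equivalences for $\E=\MGL_{(p)}$.
\end{lemma}
\begin{proof}
The fiber of the $q$th edge map is $\map(T^q,f_{q+1}\MGL_{(p)})$.
The motivic cohomology of $k$ in positive weights is torsion of order prime to $p$ \cite{Qui}, \cite{GL}.
By (F3) it follows that $\map(T^q,s_j\MGL_{(p)})=0$ for $j>q$.
Hence the fiber is equivalent to $\map(T^q,f_j\MGL_{(p)})$ for every $j>q$.
By (F3) again, $f_j\MGL$ is $j$-connective, so this mapping spectrum is $(j-q)$-connective.
As $j$ is arbitrary, the fiber vanishes.
\end{proof}

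The next argument is Bousfield's method for nilpotent completions.
Motivic versions are due to Mantovani and to Bachmann and {\O}stv{\ae}r \cite{BO}.

\begin{lemma}\label{lem:edgeeta}
The edge maps \eqref{eq:edge} are equivalences for $X=\unit_{(p)}/\eta$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:edgeMGL} and (F2), the edge maps are equivalences for each $\MGL^{\wedge(n+1)}\wedge X$.
In view of Lemma \ref{lem:descent}, it suffices to prove
\[
\lim_n\map(T^q,I^{\wedge n}\wedge X)=0,
\]
where $I$ is the fiber of $\unit\to\MGL$.
Note that $I$ is connective.

Say that $Y$ has \emph{exponent} $a$ if $I^{\wedge a}\wedge Y\to Y$ is null.
An extension of objects with exponents $a$ and $b$ has exponent $a+b$.
Let $F$ be an object of the heart on which $\eta$ acts by zero.
Then $F\to\MGL\wedge F\to\tau_{\leq0}(\MGL\wedge F)$ is an equivalence, so $F$ has exponent $1$.

Now let $Y=I^{\wedge n}\wedge X$.
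It is connective, and it is annihilated by $\eta^2$ because it is a cofiber of multiplication by $\eta$.
Each homotopy object of $Y$ therefore has exponent $2$, and $\tau_{\leq m}Y$ has exponent $2m+2$.
By naturality, the composite
\[
I^{\wedge(2m+2)}\wedge Y\longrightarrow Y\longrightarrow\tau_{\leq m}Y
\]
is null.
Thus its first map is zero on homotopy objects in degrees $\leq m$.
It follows that every tower of groups $\{\pi_{a,b}(I^{\wedge n}\wedge X)\}_n$ is pro-zero, and the limit vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:charp}]
Let $Q_q$ be the cofiber of the edge map $\map(T^q,\unit_{(p)})\to(A_q)_{(p)}$.
Lemma \ref{lem:edgeeta} and the cofiber sequence $\Sigma^{-1}T\to\unit\to\unit/\eta$ give $\Sigma^{-1}Q_{q-1}\simeq Q_q$ for all $q$.

We claim that $Q_{-1}=0$.
Since $A_{-1}=0$, this means that $\pi_{*,-1}\unit_{(p)}=0$.
Bachmann and Hopkins \cite[\S7]{BHop} prove that
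\[
\pi_{*,*}\unit^\wedge_p\cong\Ext(\mathsf{BP}_{2*}\mathsf{BP})\otimes_{\Z[\eta]}K^{MW}_*(k)^\wedge_p .
\]
The first factor lies in weights $\geq0$.
So does the second, because $K^{MW}_i(k)$ is torsion of order prime to $p$ for $i>0$.
Hence $p$ acts invertibly on $\pi_{*,-1}\unit_{(p)}$, and these groups are rational.
Since $-1$ is a sum of squares in $k$, the rational sphere is rational motivic cohomology \cite[\S16]{CD}.
The latter vanishes in this weight because $k^\times\otimes\mathbb Q=0$.
This proves the claim, and therefore $Q_q=0$ for all $q$.

The functor $\F$ sends $T^q$ to the free $A$-module on a generator of weight $q$.
The map it induces on spectra of maps out of $T^q$ is the edge map.
Thus, $p$-locally, $\F$ takes a set of compact generators to a set of compact generators, and it is an equivalence on the mapping spectra between them.
It preserves colimits, so it is an equivalence.

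Slices of cellular spectra are cellular, by Theorem \ref{thm:cellular}(i) and the cellularity of $\MZ$.
The cofiber of $f_qT^j\to T^j$ is a finite extension of such slices.
Hence $f_q$ preserves cellular spectra.
If $\E$ is $q$-effective, then $\F(\E)$ vanishes in weights $<q$.
Conversely, let $\E$ be $p$-local and cellular with $\F(\E)$ vanishing in weights $<q$.
Then $\F$ inverts $f_q\E\to\E$, so $\E$ is $q$-effective.
Thus $\F$ matches the two families of subcategories from which the towers and their multiplicative structures are defined.

For the last assertion, compose $p$-localization, the inverse of $\F$ for $k=\Fp$, and pullback to $S$.
Then apply Lemma \ref{lem:basechange}.
\end{proof}

\begin{corollary}\label{cor:rigid}
Let $k$ be algebraic over $\Fp$, and let $\E_1,\dots,\E_r,\E$ be $p$-local even spectra over $k$.
Then $\Map(\E_1\wedge\dots\wedge\E_r,\E)$ is the discrete set of comodule maps $N(\E_1)\otimes\dots\otimes N(\E_r)\to N(\E)$.
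In particular, for any colored operad $\caO$, a $\pi_0\caO$-algebra structure on such spectra in the homotopy category lifts uniquely to an $\caO$-algebra structure.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:charp} and the equivalence \eqref{eq:unit}, the mapping space can be computed in $\QCoh(\MFG)$.
Now apply Lemma \ref{lem:discrete}.
\end{proof}

\begin{remark}\label{rem:sharp}
Theorem \ref{thm:charp} holds for no other field.
The module $\F(\MZ)$ is concentrated in weight zero.
So if $\F$ is fully faithful $p$-locally, the $p$-local motivic cohomology of $k$ vanishes in positive weights.
But $H^0(k,\Z/p(p-1))\neq0$ if $p$ is invertible in $k$, and $k^\times\otimes\mathbb Q\neq0$ if $k$ is transcendental over $\Fp$.
\end{remark}

\section{Motivic spectra}\label{sec:spectra}

We now take up the questions of \cite[\S6]{GRSO}.
The base scheme is basic.
Equivalences obtained over $\Spec(\Z)$ hold over every scheme, by Lemma \ref{lem:basechange}.

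Call $B\in\CAlg(\D(\Z)^\Z)$ \emph{formal} if it is equivalent to the commutative differential graded algebra $\pi_*B$ with zero differential.
By Proposition \ref{prop:algebras}, this holds if and only if $\Phi(B)$ and $\Phi(\pi_*B)$ are equivalent as graded motivic $E_\infty$-ring spectra.
In that case we call $\Phi(B)$ formal as well.

\begin{lemma}\label{lem:formal}
If $B$ is formal and $\pi_iB_q=0$, then every element of $\pi_i(B\otimes\Fp)_q$ has square zero.
\end{lemma}
\begin{proof}
By formality, $\pi_*(B\otimes\Fp)\cong\mathrm{Tor}^\Z_*(\pi_*B,\Fp)$ as rings, and products add Tor-degrees.
The hypothesis places the element in $\mathrm{Tor}_1$.
Its square lies in $\mathrm{Tor}_2=0$.
\end{proof}

\subsection{The sphere and Eilenberg--Mac\,Lane spectra}

Theorem \ref{thm:sphere} solves the problem of \cite[\S6.1]{GRSO}.
One cannot replace the cobar complex in it by the Adams--Novikov $E_2$-term.

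\begin{proposition}
For every prime $p$, the algebra $s_*\unit_{(p)}$ is not formal.
\end{proposition}
\begin{proof}
We have $\pi_0A_{p-1}=0$, whereas $v_1\in\pi_0(A\otimes\Fp)_{p-1}$ has nonzero square.
Apply Lemma \ref{lem:formal}.
\end{proof}

Since $\F$ is symmetric monoidal, $L\otimes_AL\simeq L^1$.
The formulas of \cite[\S6.1]{GRSO} for the dual rigid Steenrod algebras thus become equivalences of graded $E_\infty$-algebras
\[
s_*(\mathsf{M}R\wedge\mathsf{M}R)\simeq\Phi(R\otimes_AR)\simeq\Phi(R\otimes_LL^1\otimes_LR),\qquad R=\Z\text{ or }\Fp .
\]
The tensor products are derived, and $L\to R$ classifies the additive formal group law.
The algebra on the right is the ring of functions on the derived scheme of strict automorphisms of that law.

\subsection{Algebraic $K$-theory}

The spectrum $\KGL$ is cellular, and $s_q\KGL\simeq\Sigma^{2q,q}\MZ$ with generator $\beta^q$, where $\beta$ is the Bott element \cite{BEM}.
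The following answers the question of \cite[\S6.2]{GRSO}.

\begin{proposition}
Let $P$ be a graded $E_\infty$-ring spectrum whose underlying graded ring in the homotopy category is $\MZ[\beta^{\pm1}]$, with $\beta$ of bidegree $(2,1)$ and weight $1$.
Then $P\simeq\Phi(\Z[\beta^{\pm1}])$.
In particular, $s_*\KGL$ is equivalent to the periodization of $\MZ$ constructed in \cite{Spi2}.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:algebras}, $P\simeq\Phi(B)$ for some $B$.
The groups $\pi_iB_q=\pi_{2q+i,q}P_q$ show that $B$ is the discrete ring $\Z[\beta^{\pm1}]$.
\end{proof}

\subsection{Hermitian $K$-theory}

Let the base be a field of characteristic different from two.
We use the following facts.
\begin{enumerate}
\item[(H1)] $\KQ$ is cellular \cite{RSO2}.
The forgetful map $\KQ\to\KGL$ is a $C_2$-equivariant map of $E_\infty$-ring spectra \cite{CHN}.
Here $C_2$ acts trivially on $\KQ$, and by duality on $\KGL$, so that $\beta\mapsto-\beta$.
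\item[(H2)] There is a cofiber sequence $\Sigma^{1,1}\KQ\xrightarrow{\eta}\KQ\to\KGL$ \cite{RO1}.
\item[(H3)] $\pi_{2q+i,q}s_q\KQ=0$ for $i>0$, and $\pi_{1,1}s_1\KQ\neq0$.
This is part of the additive computation of the slices in \cite{RO1}.
\end{enumerate}

\begin{theorem}
There are equivalences of graded $E_\infty$-algebras
\[
s_*\KQ\simeq\Phi\big(\Z[\beta^{\pm1}]^{hC_2}\big),\qquad s_*\KT\simeq\Phi\big(\Z[\beta^{\pm1}]^{tC_2}\big).
\]
Neither $s_0\KQ$ nor $s_0\KT$ is formal.
\end{theorem}
\begin{proof}
Put $C=\F(\KQ)$ and $B=\Z[\beta^{\pm1}]^{hC_2}$.
By (H1) there is a map of commutative $A$-algebras $\theta\colon C\to B$.
Group cohomology gives
\[
\pi_*B=\Z[\beta^{\pm2},x]/(2x),\qquad x\in\pi_{-1}B_1 .
\]
Let $\bar\eta\in\pi_{-1}A_1\cong\Z/2$ be the image of $\eta$ under the edge map.
Applying $\F$ to (H2) and using (H3), we obtain exact sequences
\begin{equation}\label{eq:wood}
0\to\pi_0C_q\to\Z\beta^q\to\pi_0C_{q-1}\xrightarrow{\bar\eta}\pi_{-1}C_q\to0
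\end{equation}
and isomorphisms $\bar\eta\colon\pi_{-i}C_{q-1}\to\pi_{-i-1}C_q$ for $i\geq1$.
Since $\pi_{-1}C_1\neq0$, the class $\bar\eta$ is nonzero.
It is therefore the Bockstein of $v_1\in\pi_0(A\otimes\mathbb F_2)_1$.

The image of $v_1$ in $\pi_0(B\otimes\mathbb F_2)_1$ is nonzero, because it maps further to $\beta\in\mathbb F_2[\beta^{\pm1}]$.
The Bockstein is injective on this group, as $\pi_0B_1=0$.
Hence $\bar\eta$ maps to $x$.

The image of $\pi_0C_q$ in $\Z\beta^q$ is $C_2$-invariant, so $\pi_0C_q=0$ for odd $q$.
For even $q$, \eqref{eq:wood} then gives $\pi_0C_q=\Z\beta^q$ and $\pi_{-1}C_q=0$.
For odd $q$, it shows that $\pi_{-1}C_q$ is generated by $\bar\eta\beta^{q-1}$.
This class has order at most two and maps to $x\beta^{q-1}$.
So $\theta$ is an isomorphism on $\pi_i$ for $i\geq-1$.
Multiplication by $\bar\eta$ and $x$ shows that it is an isomorphism in all degrees.
Theorem \ref{thm:cellular}(i) now gives the first equivalence.

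Since $\KT=\KQ[\eta^{-1}]$, we have $\F(\KT)\simeq B[x^{-1}]$.
The map from $B$ to the Tate construction inverts $x$ and is the localization at $x$ on homotopy groups.
This gives the second equivalence.

Finally, $\pi_{-1}\Z^{hC_2}=\pi_{-1}\Z^{tC_2}=0$.
The generator of $H^1(C_2,\mathbb F_2)$ has nonzero square, both in ordinary and in Tate cohomology.
Apply Lemma \ref{lem:formal}.
\end{proof}

Thus the $E_\infty$-structure on $s_0\KQ$ asked about in \cite[\S6.3]{GRSO} comes from topology, but from the cochains of $\mathbb{RP}^\infty$ rather than from its cohomology ring.

\subsection{Algebraic cobordism}

Theorem \ref{thm:cellular}(i) and Lemma \ref{lem:verify} give an equivalence of graded $E_\infty$-algebras
\[
s_*\MGL\simeq\Phi(L)=\Phi(\Z[x_1,x_2,\dots]).
\]
This answers the question of \cite[\S6.4]{GRSO}.

More generally, let $\E$ be the quotient of $\MGL$ or $\MGL_{(p)}$ by a regular sequence of homogeneous elements of $L$, and let $R$ be the corresponding quotient of $L$ or $L_{(p)}$.
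Since $\F$ preserves colimits, $\F(\E)=R$ and $\F(\MGL\wedge\E)=L^1\otimes_LR$.
The latter is discrete by flatness, so $\E$ is even.
Moreover $s_*\E\simeq\Phi(R)$ is a graded $E_\infty$-algebra, whether or not $\E$ has an $E_\infty$-structure.

For example, this applies to the motivic Brown--Peterson spectrum at $p$.
By Corollary \ref{cor:rigid}, its homotopy commutative multiplication refines uniquely to an $E_\infty$-structure over $\Fp$.

\appendix
\section{Formal groups and comodules}\label{app}

A general reference for this appendix is \cite{Rav}.
Let $L^n=\pi_{2*}\MU^{\wedge(n+1)}$, with $\pi_{2q}$ in weight $q$.
Then $L^0=L$ is the Lazard ring.
The ring
\[
L^n=L[b^{(j)}_i\mid i\geq1,\ 1\leq j\leq n]
\]
classifies chains of $n$ strict isomorphisms of formal group laws, and the coface maps of $L^\bullet$ are flat.
Since the grading records the action of $\mathbb G_m$ on coordinates, flat descent gives
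\[
\QCoh(\MFG)=\lim_{[n]\in\Delta}\Mod_{L^n}(\D(\Z)^\Z).
\]
The objects with discrete terms are the graded comodules over the Hopf algebroid $(L^0,L^1)$.

Put $A=\Tot\,L^\bullet$, a commutative algebra in $\D(\Z)^\Z$.
There is an adjunction
\[
u\colon\Mod_A(\D(\Z)^\Z)\rightleftarrows\QCoh(\MFG)\colon R\Gamma,
\]
in which $u(V)=L^\bullet\otimes_AV$ is symmetric monoidal and $R\Gamma$ is totalization.
On a comodule, $R\Gamma$ is the cobar complex.
The unit is an equivalence on $A$ by definition, so $u$ is fully faithful on compact modules.
It takes the free modules of rank one to the powers of the line bundle $\omega$.
Hence $\Mod_A(\D(\Z)^\Z)$ is the ind-completion of the thick subcategory of $\QCoh(\MFG)$ generated by these powers.
We denote it by $\IndCoh(\MFG)$; compare Hovey's stable category of comodules \cite{Hov}.

\begin{lemma}\label{lem:discrete}
Let $N_1,\dots,N_r,N$ be comodules, with $r\geq0$.
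The space of maps $N_1\otimes\dots\otimes N_r\to N$ in $\QCoh(\MFG)$ is the discrete set of comodule maps from the underived tensor product to $N$.
\end{lemma}
\begin{proof}
It is the limit over $[n]$ of spaces of maps of $L^n$-modules with connective source and discrete target.
Each of these is the set of maps out of $\pi_0$ of the source.
\end{proof}

We have $\pi_{-s}A_q=\Ext^{s,2q}_{\MU_*\MU}(\MU_*,\MU_*)$.
The following classical computations are used in the text.
\begin{itemize}
\item[(i)] $A_q=0$ for $q<0$, $A_0=\Z$, and $\pi_0A_q=0$ for $q>0$.
\item[(ii)] $\pi_0(A\otimes\Fp)=\Fp[v_1]$, with $v_1$ of weight $p-1$.
\item[(iii)] $A_1$ is the complex $\Z\xrightarrow{2}\Z$ in degrees $0$ and $-1$.
For $p=2$, the Bockstein of $v_1$ generates $\pi_{-1}A_1$, and the multiplicative formal group law sends $v_1$ to $\beta$ modulo $2$.
\end{itemize}

\end{document}
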